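\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\DEF}[1]{{\em #1\/}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\claim}[1]{\bigskip\noindent{\bf (#1)}}

\title[Nearly linear cycles in symmetric digraphs]{Cycles of nearly linear length in vertex transitive digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every connected vertex transitive digraph on $n\ge2$ vertices has a directed cycle of length at least $cn/(\log n)^C$, where $c$ and $C$ are positive absolute constants. This determines the guaranteed length of a longest cycle in such digraphs up to a polylogarithmic factor. The best earlier bound was of order $\sqrt n$. The proof handles one case by the theorem of DeVos and Mohar that a small separation forces a vertex transitive graph to be ring-like, and shows that a large ring can be found inside the digraph even when there is no small separation.
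\end{abstract}

\maketitle

\section{Overview}

The search for long cycles in symmetric structures has an undirected side and a directed side. In groups, these correspond to generating sets which are closed under inverses and to those which are not. On the undirected side, the order of magnitude of a longest cycle is now known. On the directed side even its exponent has been open. Our main result, Theorem \ref{main_thm}, shows that this exponent is $1$.

All graphs, digraphs and groups in this paper are finite, apart from lattices and their coefficient groups. Digraphs have no loops or parallel arcs, but cycles of length two are allowed. Walks and cycles in a digraph are directed, while distance, diameter and connectivity refer to the underlying graph. A connected vertex transitive digraph is Eulerian, and hence strongly connected. We write $\log$ for the logarithm to base $2$.

We begin with a survey of what is known.

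\medskip

\subsection*{Long Cycles in Graphs}

Lov\'asz asked in 1969 whether every connected vertex transitive graph has a Hamilton path. The first general bound is due to Babai.

\begin{theorem}[Babai \cite{Bab}]
Every connected vertex transitive graph on $n\ge3$ vertices has a cycle of length $\Omega(\sqrt n)$.
\end{theorem}

The exponent was raised to $3/5$ by DeVos \cite{DeV} and, after further improvements, to $2/3-o(1)$ by Buci\'c, Christoph, Pokrovskiy and Steiner \cite{BCPS}. Li and Methuku \cite{LM2} then reached $1-o(1)$, and the remaining loss was removed shortly afterwards.

\begin{theorem}[Ma and Zhao \cite{MZ}]
Every connected vertex transitive graph on $n\ge3$ vertices has a cycle of length $\Omega(n)$.
\end{theorem}

\medskip

\subsection*{Long Cycles in Digraphs}

Trotter and Erd\H{o}s \cite{TE} showed that infinitely many products of two directed cycles have no Hamilton cycle. Alspach \cite{Als} asked in 1981 how far from Hamiltonian a connected vertex transitive digraph can be. Buci\'c, Hendrey, Mohar, Steiner and Yepremyan \cite{BHMSY} showed that a longest cycle can miss arbitrarily many vertices. They also proved that there is always a cycle of length $\Omega(n^{1/3})$. The best lower bound that we know of is the following.

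\begin{theorem}[Li and Methuku \cite{LM1}]
Every connected vertex transitive digraph on $n\ge2$ vertices has a cycle of length $\Omega(\sqrt n)$.
\end{theorem}

The product of two long directed cycles shows why the undirected methods do not carry over. Two adjacent vertices may be joined in one direction only by very long paths. Two disjoint cycles which run side by side cannot be merged by any local change.

Here is our main result.

\begin{theorem}
\label{main_thm}
There are constants $c,C>0$ such that every connected vertex transitive digraph on $n\ge2$ vertices has a cycle of length at least $cn/(\log n)^C$.
\end{theorem}

No assumption is made on the degree. We have not tried to optimize $C$. Our proof does not give $C=0$, so the question whether there is always a cycle of linear length remains open.

Applied to Cayley digraphs, the theorem has the following form.

\begin{corollary}
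Let $S$ generate a group $\Gamma$ of order $n\ge2$. Then there are $s_1,\dots,s_L\in S$ with $L\ge cn/(\log n)^C$ such that $s_1s_2\cdots s_L=1$ and the products $s_1\cdots s_i$ $(1\le i\le L)$ are distinct.
\end{corollary}

\medskip

\subsection*{Structural Properties}

Let $G$ be a graph and $A\subseteq V(G)$. We write $\partial A$ for the set of vertices outside $A$ with a neighbor in $A$. The \DEF{depth} of $A$ is the largest distance from a vertex of $A$ to $V(G)\setminus A$. A vertex transitive graph is \DEF{$(s,t)$-ring-like} if it has a system of imprimitivity whose blocks have size $s$ and are arranged in a cyclic order, such that this order is preserved (up to reversal) by all automorphisms and adjacent vertices lie in blocks at most $t$ apart. We use the following part of the main theorem of \cite{DM}.

\begin{theorem}[DeVos and Mohar \cite{DM}]
\label{dm_thm}
Let $G$ be a connected vertex transitive graph, and let $A$ be a nonempty set of at most half of its vertices such that $G[A\cup\partial A]$ is connected. Put $k=|\partial A|$. If the depth of $A$ exceeds $k$ and the diameter of $G$ is at least $31(k+1)^2$, then $G$ is $(s,t)$-ring-like for some $s,t$ with $st\le k/2$.
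\end{theorem}

The idea behind this theorem is that translates of a tube can be fitted end to end until they close up into a ring, and that an integer voltage records the winding around the ring. Rings suit digraphs well. A closed directed walk with nonzero winding contains a directed cycle with nonzero winding, and such a cycle has to be long. Theorem \ref{dm_thm} therefore disposes of digraphs with a small separation. In all other digraphs we build a ring ourselves, as a subdigraph.

The construction depends on growth. In a vertex transitive digraph, let $b(r)$ be the number of vertices at distance at most $r$ from a given vertex. Theorem \ref{dm_thm} will allow us to assume that $b(r)\ge r^2/2$ for the radii that matter, and the next two lemmas cover what remains.

\begin{lemma}[Fast Growth Lemma]
\label{fast_lem}
Let $n$ be sufficiently large. Let $D$ be a connected digraph on $n$ vertices whose arcs form at most $\log n$ orbits under a vertex transitive group of automorphisms. If $b(r)\ge r^5$ for some integer $r\ge\log^8n$, then $D$ has a cycle of length at least $n/(4r^5)$.
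\end{lemma}

\begin{lemma}[Slow Growth Lemma]
\label{slow_lem}
There is a constant $C_0\ge9$ such that the following holds for all sufficiently large $n$. Let $D$ be a connected vertex transitive digraph on $n$ vertices. If $r^2/2\le b(r)\le r^5$ for all integers $r$ with $\log^8n\le r\le\log^{C_0}n$, then $D$ has a cycle of length at least $n/\log^{C_0}n$.
\end{lemma}

These lemmas are proved in Sections \ref{sect:fast} and \ref{sect:slow}. The second relies on a finitary form of Trofimov's theorem, of which we need only the following consequence.

\begin{theorem}[Tessera and Tointon \cite{TT}]
\label{tt_thm}
There is an integer $k$ with the following property. Let $\Gamma$ be a vertex transitive group of automorphisms of a connected graph, and suppose that $b(r)\le r^5$ for some $r\ge k$. Then $\Gamma$ has a normal subgroup $H$ whose orbits have diameter at most $kr$, such that the permutation group induced by $\Gamma$ on the set of $H$-orbits has point stabilizers of order at most $k$ and has a nilpotent subgroup of class and index at most $k$.
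\end{theorem}

The closest earlier work is the undirected argument of Li and Methuku \cite{LM2}. They also use the theorem of Tessera and Tointon to isolate a nilpotent case, and they join short random paths by the local lemma. Theorem \ref{dm_thm} was applied to long undirected cycles by Ma and Zhao \cite{MZ}. Other borrowed ideas are credited where they appear.

\section{Rings}

The purpose of this section is to turn rings into long cycles. For $i\in\ZZ_N$ let $|i|_N$ be the least absolute value of an integer representing $i$.

Suppose that $\theta$ maps the vertices of a digraph to $\ZZ_N$, and that every arc $uv$ satisfies $|\theta(v)-\theta(u)|_N\le t$, where $t<N/2$. The \DEF{voltage} of $uv$ is the integer in $[-t,t]$ representing $\theta(v)-\theta(u)$, and the voltage of a walk is the sum of the voltages of its arcs. Every closed walk has voltage divisible by $N$ and decomposes into cycles. So if some closed walk has nonzero voltage, then there is a cycle of length at least $N/t$.

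An \DEF{$(N,w)$-ring} in a digraph is a family of walks $W_i$ $(i\in\ZZ_N)$ such that $W_{i+1}$ starts where $W_i$ ends, and $W_i$ and $W_j$ have no common vertex when $|i-j|_N>w$. The walks are allowed to repeat vertices.

\begin{lemma}[Ring Lemma]
\label{ring_lem}
If a digraph has an $(N,w)$-ring with $w\ge1$ and $N>4w$, then it has a cycle of length at least $N/(2w)$.
\end{lemma}

\begin{proof}
Consider the union of the walks. For each of its vertices $v$, choose $\theta(v)\in\ZZ_N$ with $v\in W_{\theta(v)}$. For $i\in\ZZ$ and $v\in W_i$, let $\theta_i(v)$ be the integer in $[i-w,i+w]$ representing $\theta(v)$. Voltages are defined with $t=2w$, and an arc $uv$ of $W_i$ has voltage $\theta_i(v)-\theta_i(u)$. If $v$ is the last vertex of $W_i$, then $\theta_i(v)$ and $\theta_{i+1}(v)$ are congruent and differ by at most $2w+1<N$, so they are equal. Since $\theta_N=\theta_0+N$, the closed walk $W_0W_1\cdots W_{N-1}$ has voltage $N$.
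\end{proof}

\begin{lemma}
\label{ringlike_lem}
Let $D$ be a connected vertex transitive digraph on $n$ vertices whose underlying graph is $(s,t)$-ring-like with $2st<n$. Then $D$ has a cycle of length at least $n/(st)$.
\end{lemma}

\begin{proof}
Let $N=n/s$, and let $\theta(v)\in\ZZ_N$ be the position of the block containing $v$. It suffices to find a closed walk with nonzero voltage, so suppose there is none. As $D$ is strongly connected, there is then a function $h:V(D)\to\ZZ$ with $h\equiv\theta\pmod N$ such that every arc $uv$ has voltage $h(v)-h(u)$.

An automorphism $\gamma$ of $D$ either preserves all voltages or negates them all. Hence $h\circ\gamma=\pm h+c$ for some integer $c$. The map $x\mapsto\pm x+c$ permutes the finite set $h(V(D))$, so it preserves the pair of extreme values of $h$. By transitivity, $h$ takes at most two values. But $\theta$ takes $N\ge3$ values, a contradiction.
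\end{proof}

\section{Coupling}

Although two nearby vertices need not be joined by a short walk, they do have nearly the same future and nearly the same past. This is our substitute for short connecting paths. The proof is the entropy argument of Kaimanovich and Vershik \cite{KV}, in the quantitative form used in \cite{BDKY}.

Let $D$ be a connected digraph on $n\ge2$ vertices whose arcs form $m$ orbits under a vertex transitive group of automorphisms. The \DEF{lazy walk} stays where it is with probability $1/2$. Otherwise it chooses one of the $m$ orbits uniformly, and follows a uniformly chosen outgoing arc of that orbit. Each orbit is a regular digraph with equal indegree and outdegree. So the transition matrix $P$ is doubly stochastic, and its transpose describes the lazy walk on the reverse of $D$. We write $\|\cdot\|$ for total variation distance.

\begin{lemma}[Coupling]
\label{coupling_lem}
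If $\dist(x,y)\le r$ and $T\ge1$, then
\[
 \|P^T(x,\cdot)-P^T(y,\cdot)\|\le 2r\sqrt{m\log n/T},
\]
and the same bound holds for $\|P^T(\cdot,x)-P^T(\cdot,y)\|$.
\end{lemma}

\begin{proof}
Let $(X_t)$ be the lazy walk from $x$, and let $h_t$ be the entropy of $X_t$ in natural units. By transitivity, the mutual information of $X_1$ and $X_t$ is $h_t-h_{t-1}$. By the data processing inequality this does not increase with $t$, so it is at most $\ln n/T$ when $t=T+1$. In terms of relative entropy, this says that
\[
 \sum_y P(x,y)\,{\rm KL}\bigl(P^T(y,\cdot)\,\big|\,P^{T+1}(x,\cdot)\bigr)\le \frac{\log n}{T}.
\]
The term $y=x$ has weight $1/2$. The arcs $xy$ of one orbit have total weight $1/(2m)$, and all give the same relative entropy. So each relative entropy in the sum is at most $2m\log n/T$. Pinsker's inequality gives
\[
 \|P^T(y,\cdot)-P^{T+1}(x,\cdot)\|\le\sqrt{m\log n/T}
\]
when $y=x$ or $xy$ is an arc. The triangle inequality now gives the first bound, and reversing all arcs gives the second.
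\end{proof}

\section{Fast Growth}
\label{sect:fast}

The goal of this section is to prove Lemma \ref{fast_lem}. We divide the vertices into cells and build an Eulerian network of random walks between the cells. This network has no small cuts, so a sparse sample of it still contains a connected Eulerian subdigraph. An Euler tour of this subdigraph is then realized as a ring. The combination of sampling with Hoffman's theorem comes from work on the asymmetric traveling salesman problem \cite{AGMOS}.

We use four standard facts.

\begin{enumerate}[label={\rm (\alph*)}]
\item If $Y$ is a sum of independent random variables with values in $[0,a]$, then $\PP(Y\ge y)\le\exp((2\EE Y-y)/a)$.
\item (Karger and Stein \cite{KS}) If an edge-weighted graph on $N$ vertices has minimum cut $\lambda>0$ and $j$ is a positive integer, then at most $N^{2j}$ cuts have weight at most $j\lambda$.
\item (Hoffman; see \cite[Chapter 11]{Sch}) Give the arcs of a directed multigraph integer lower and upper bounds, the former not exceeding the latter. Suppose that for every vertex set, the lower bounds on the entering arcs sum to at most the upper bounds on the leaving arcs. Then there is an integer circulation within the bounds.
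\item (The local lemma; see \cite[Chapter 5]{AS}) Suppose that in a finite family of events with a dependency graph, each event has probability at most $1/4$, and the probabilities of the neighbors of each event sum to at most $1/4$. Then with positive probability none of the events occurs.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{fast_lem}]
Put $a=r^5$. Choose a maximal family of disjoint balls of radius $r$, and assign every vertex to a nearest center. This partitions $V(D)$ into sets of size at least $a$ and diameter at most $4r$. Split these sets further into \DEF{cells} of size at least $a$ and less than $2a$. The number $N$ of cells is at least $n/(2a)$. We shall find a cycle of length at least $N/2$, so we may assume that $N>4$.

By Lemma \ref{coupling_lem} there is $T=O(r^2\log^2n)$ such that $Q=P^T$ satisfies
\begin{equation}
\label{eq:close}
 \|Q(x,\cdot)-Q(x',\cdot)\|\le10^{-5},\qquad \|Q(\cdot,x)-Q(\cdot,x')\|\le10^{-5}
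\end{equation}
whenever $\dist(x,x')\le8r+1$.

Consider a pair $(x,z)$ with $Q(x,z)>0$. An \DEF{alternative start} for this pair is a vertex $x'$ in the cell of $x$ with $Q(x',z)\ge Q(x,z)/2$. The pair is \DEF{out-good} if at least $99\%$ of the vertices in the cell of $x$ are alternative starts. Similarly, an \DEF{alternative end} is a vertex $z'$ in the cell of $z$ with $Q(x,z')\ge Q(x,z)/2$, and the pair is \DEF{in-good} if at least $99\%$ of that cell consists of alternative ends.

Fix $x$ and choose $z$ according to $Q(x,\cdot)$. By \eqref{eq:close}, a given vertex in the cell of $x$ fails to be an alternative start with probability at most $2\cdot10^{-5}$. By Markov's inequality, $(x,z)$ fails to be out-good with probability at most $\varepsilon=1/500$. In the same way, if $z$ is fixed and $x$ is chosen according to $Q(\cdot,z)$, then $(x,z)$ fails to be in-good with probability at most $\varepsilon$.

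We cannot simply discard the bad pairs, since this would destroy the balance at the cells. Instead we walk through them. Let $(Z_i)_{i\in\ZZ}$ be the stationary Markov chain with matrix $Q$ and uniform marginals. An even integer $i$ is a \DEF{junction} if $(Z_{i-1},Z_i)$ is in-good and $(Z_i,Z_{i+1})$ is out-good. If $K$ given even integers all fail to be junctions, then at least half of them fail for the same one of the two reasons. By the Markov property, applied forwards or backwards in time, this has probability at most
\begin{equation}
\label{eq:tail}
 2\cdot2^K\varepsilon^{K/2}\le2\cdot11^{-K}.
\end{equation}
In particular, there are almost surely infinitely many junctions in both directions.

The \DEF{mass} of a sequence $\alpha=(z_0,\dots,z_{2j})$ with $j\ge1$ is
\[
 \mu(\alpha)=n\,\PP(\text{$0$ and $2j$ are consecutive junctions, and $Z_i=z_i$ for $0\le i\le2j$}).
\]
A \DEF{link} is a sequence of positive mass. We view it as an arc from the cell of $z_0$ to the cell of $z_{2j}$. Every link has mass at most $1$, and the total mass is at most $n$. Put $K=\lceil\log n\rceil$ and call a link \DEF{short} if $j\le K$. By \eqref{eq:tail}, the links which are not short have total mass less than $1$.

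For a nonempty proper subset $\cX$ of the set of cells, let $f(\cX)$ be the total mass of the links leaving $\cX$. We proceed with three claims.

\claim1 We have $f(\cX)=f(\cX^c)\ge a/4$ for every $\cX$.

\smallskip

By stationarity, the links starting at a vertex $x$ and the links ending at $x$ both have total mass $n\,\PP(0\text{ is a junction},\ Z_0=x)$. This gives the equality.

Since $D$ is connected, some cell $C\in\cX$ is joined by an edge to a cell $C'\notin\cX$. Let $\chi(z)$ be the probability, given $Z_1=z$, that at the first positive junction the chain lies in a cell of $\cX$. This event depends only on $Z_1,Z_2,\dots$. Let $x\in C$ and $x'\in C'$. The links from $x$ which leave $\cX$, and the links from $x'$ which enter $\cX$, have mass at least
\[
 (1-\varepsilon)\Bigl(\sum_zQ(x,z)(1-\chi(z))-\varepsilon\Bigr)
 \quad\text{and}\quad
 (1-\varepsilon)\Bigl(\sum_zQ(x',z)\chi(z)-\varepsilon\Bigr)
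\]
respectively. By \eqref{eq:close} these two numbers sum to at least $1/2$. Summing over $a$ disjoint pairs $x,x'$ gives $f(\cX)+f(\cX^c)\ge a/2$, which proves the claim.

\bigskip

A \DEF{bridge} from $x$ to $z$ is a lazy walk of $T$ steps from $x$, conditioned to end at $z$. We regard it as a walk in $D$ by ignoring the steps at which it stays put. We \DEF{realize} a short link $\alpha=(z_0,\dots,z_{2j})$ as follows. Choose $x$ and $y$ independently and uniformly in the cells of $z_0$ and $z_{2j}$. The realization \DEF{fails} unless $x$ is an alternative start for $(z_0,z_1)$ and $y$ is an alternative end for $(z_{2j-1},z_{2j})$. Failure has probability at most $1/50$. If it does not fail, the realization is the concatenation of independent bridges through $x,z_1,\dots,z_{2j-1},y$.

Let $h_\alpha(v)$ be the probability that the realization does not fail and visits $v$. For short links $\alpha,\beta$ put
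\[
 \kappa(\alpha,\beta)=\sum_vh_\alpha(v)h_\beta(v).
\]
This is an upper bound for the probability that independent realizations of $\alpha$ and $\beta$ meet.

\claim2 For every short link $\alpha$ we have $\sum_\beta\mu(\beta)\kappa(\alpha,\beta)\le\Delta_0$, where $\Delta_0=6(T+1)(2KT+1)$.

\smallskip

Since $\sum_vh_\alpha(v)\le2KT+1$, it suffices to show that $\sum_\beta\mu(\beta)h_\beta(v)\le6(T+1)$ for every $v$. Let $g_{xz}$ be the probability that a bridge from $x$ to $z$ visits $v$. As $P$ is doubly stochastic,
\[
 \sum_{x,z}Q(x,z)g_{xz}\le\sum_x\sum_{t=0}^TP^t(x,v)=T+1.
\]
The total mass of the links in which $x$ is immediately followed by $z$, counted with multiplicity, is $2Q(x,z)$ by stationarity. So the bridges other than the first and last contribute at most $2(T+1)$.

The links beginning with $(z_0,z)$ have mass at most $Q(z_0,z)$, and this is at most $2Q(x,z)$ for each alternative start $x$. So the first bridges contribute at most
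\[
 \sum_{\text{cells }C}\ \sum_{z_0,x\in C}\frac1{|C|}\sum_z2Q(x,z)g_{xz}\le2(T+1).
\]
The same bound holds for the last bridges, and the claim follows.

\claim3 There is a set $\mathcal H$ of short links which forms a connected Eulerian multidigraph spanning all the cells, such that $\sum_{\beta\in\mathcal H\setminus\{\alpha\}}\kappa(\alpha,\beta)\le1/100$ for every $\alpha\in\mathcal H$.

\smallskip

Put $\eta=1/(1000\log n)$, $\Delta=\Delta_0/\eta$ and $p=1/(10\Delta)$. Then $\Delta=O(r^4\log^6n)$, so $pa=\Omega(\log^2n)$. Two distinct short links \DEF{conflict} if $\kappa(\alpha,\beta)>\eta$. By (2), the links which conflict with a given link have total mass at most $\Delta$.

Go through the short links in a fixed order. Independently \DEF{mark} each link $\alpha$ with probability $p\mu(\alpha)$, and declare each marked link \DEF{special} with probability $1/10$. A link is \DEF{blocked} if it conflicts with an earlier marked link, and it is \DEF{accepted} if it is marked and not blocked. No two accepted links conflict.

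Fix $\alpha$, and consider the sum of $\kappa(\alpha,\beta)$ over the marked links $\beta\ne\alpha$ which do not conflict with $\alpha$. Its terms are at most $\eta$ and its mean is at most $p\Delta_0=\eta/10$. By (a), it exceeds $1/100$ with probability at most $2n^{-10}$. This event is independent of whether $\alpha$ is marked, and the expected number of marked links is at most $n$. So with probability $1-o(1)$, the inequality in (3) holds for the set of all accepted links.

Now fix $\cX$, write $f=f(\cX)$, and let $F$ be the set of short links leaving $\cX$. We show that the following all hold, except with probability at most $4e^{-pf/20}$.
\begin{enumerate}[label={\rm (\roman*)}]
\item At least $pf/4$ links of $F$ are accepted.
\item Some link of $F$ is both accepted and special.
\item At most $pf/4$ links of $F$ are special.
\end{enumerate}
By (a), statement (iii) fails with probability at most $e^{-pf/20}$.

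Let $Y$ be the sum, over all marked $\beta$, of the mass of the links in $F$ which conflict with $\beta$. Each term is at most $\Delta$, and $\EE Y\le p\Delta f=f/10$. By (a), we have $\PP(Y>f/3)\le e^{-pf}$. Let $U$ be the mass of the links in $F$ which are not blocked. If $Y\le f/3$, then $U\ge f-1-f/3\ge0.6f$.

Whether a link is blocked is known before its own mark is revealed. Revealing the links in order therefore gives
\[
 \EE\exp\bigl((1-e^{-1})pU-I\bigr)\le1
 \qquad\text{and}\qquad
 \EE\bigl[\exp(pU/10)\,;\ \text{(ii) fails}\bigr]\le1,
\]
where $I$ is the number of accepted links in $F$. So the probability that $U\ge0.6f$ and (i) fails is at most $e^{-0.12pf}$. The probability that $U\ge0.6f$ and (ii) fails is at most $e^{-0.06pf}$. This proves the stated bound.

Apply (b) to the graph on the cells weighted by the masses of all links. By (1), at most $2n^{2j+2}$ sets $\cX$ have $ja/4\le f(\cX)<(j+1)a/4$, and every $\cX$ is counted for some $j\ge1$. Since
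\[
 \sum_{j\ge1}8n^{2j+2}e^{-pja/80}=o(1),
\]
there is an outcome in which (i)--(iii) hold for all $\cX$ and the accepted links satisfy the inequality in (3).

Give every accepted link upper bound $1$, with lower bound $1$ if it is special and $0$ otherwise. The condition in (c) follows from (i) for $\cX$, (iii) for $\cX^c$, and $f(\cX)=f(\cX^c)$. Let $\mathcal H$ be the support of the resulting circulation. It is connected and spanning by (ii). This proves claim (3).

\bigskip

Let $\alpha_i$ $(i\in\ZZ_L)$ be an Euler tour of $\mathcal H$, so that $L\ge N$. For each $i$, independently choose a uniform vertex $x_i$ in the cell where $\alpha_i$ starts. Realize $\alpha_i$ with the vertices $x_i$ and $x_{i+1}$, using independent randomness for its bridges, and call the result $W_i$.

Our bad events are that $W_i$ fails, and, for $|i-j|_L>1$, that neither $W_i$ nor $W_j$ fails and they meet. In the second case the two realizations are independent, so the probability is at most $\kappa(\alpha_i,\alpha_j)$. Thus the events involving a given index have total probability at most $1/50+1/100$. Each event is independent of all events whose indices are at distance at least $2$ from its own. The remaining events have total probability at most $6\cdot0.03<1/4$. By (d), there is an outcome with no bad event. The walks $W_i$ then form an $(L,1)$-ring, and Lemma \ref{ring_lem} completes the proof.
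\end{proof}

\section{Slow Growth}
\label{sect:slow}

In this section we prove Lemma \ref{slow_lem}. Random walks are of no use here, since in two dimensions they cannot avoid each other. We first find a ring in an abelian quotient by following a closed geodesic on a torus. We then lift this ring through a tower of cyclic covers, adjusting its voltage so that the lifts join up into one long ring. Cycles in directed tori were studied through primitive lattice vectors by Curran and Witte \cite{CW}, and lifting along a series of subgroups is a classical method for Cayley digraphs; see \cite{Wit}.

We begin with the geodesic. Throughout, $\RR^d$ carries the maximum norm and $d\le5$. Every lattice in $\RR^d$ has a \DEF{reduced basis} $e_1,\dots,e_d$. By this we mean that the lengths $\lambda_i=|e_i|$ are nondecreasing, and that the coordinate functionals satisfy $|e_i^*(y)|=O(|y|/\lambda_i)$ with an absolute constant; see \cite{LLL}.

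\begin{lemma}
\label{lattice_lem}
There is a constant $C_1\ge1$ with the following property. Let $2\le d\le5$ and $\rho\ge1$, and let $\cL\subset\RR^d$ be a lattice with a reduced basis satisfying $\lambda_{d-1}\ge C_1\rho$. Then there are a real number $X$ and a vector $\xi\in\cL\cap[X,4X]^d$ such that the following hold.
\begin{enumerate}[label={\rm (\roman*)}]
\item $X\ge C_1^{-1}\rho^{-4}\prod_{i=1}^d\max\{1,\lambda_i\}$.
\item If $|\tau|\le1/2$ and $\dist(\tau\xi,\cL)\le\rho$, then $|\tau|X\le C_1\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $e_d^*(e_d)=1$, the values of $e_d^*$ on the cube $[2,3]^d$ fill an interval of length at least $1/\lambda_d$. After replacing $e_d$ by $-e_d$ if necessary, we can choose $u$ in this cube with $e_d^*(u)=\Theta(1/\lambda_d)$. Let $M$ be a large prime, to be chosen below, and put $X=M/e_d^*(u)=\Theta(M\lambda_d)$.

Let $\xi=\sum c_ie_i$, where $c_d=M$. For $i<d$, choose $c_i$ independently and uniformly among the integers which are not divisible by $M$ and lie within $X/(4\lambda_i)$ of $Xe_i^*(u)$. Then $|\xi-Xu|\le X$, so $\xi\in[X,4X]^d$. Each $c_i$ ranges over an interval of length $\Omega(M)$, so it lies in any given residue class modulo $M$ with probability $O(1/M)$.

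Suppose that $|\tau|\le1/2$ and $\dist(\tau\xi,\cL)\le\rho$. Applying $e_d^*$, we find an integer $j$ with $|M\tau-j|=O(\rho/\lambda_d)$, and $|j|<M$ since $M$ is large. It follows that $|\tau-j/M|X=O(\rho)$. If $j=0$, this is the conclusion of (ii). Otherwise $j\xi/M$ is within $O(\rho)$ of $\cL$, and so $jc_i/M$ is within $O(\rho/\lambda_i)$ of an integer for every $i<d$.

For fixed $j$ with $0<|j|<M$, the residue of $jc_i$ is nonzero, and only $O(M\rho/\lambda_i)$ nonzero residues have the property above. So all $d-1$ conditions hold with probability at most $1/\Pi$, where
\[
 \Pi=\prod_{i<d}\max\{1,\lambda_i/(C_2\rho)\}
\]
and $C_2\ge1$ is an absolute constant. If $C_1$ is large, then so is $\Pi$, and we choose the prime $M$ in $[\Pi/4,\Pi/2]$. There are fewer than $2M\le\Pi$ values of $j$, so some choice of $\xi$ excludes them all. This gives (ii), and (i) follows from $X=\Theta(\Pi\lambda_d)$.
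\end{proof}

\begin{proof}[Proof of Lemma \ref{slow_lem}]
Call a quantity \DEF{small} if it is at most $\log^cn$ for an absolute constant $c$ which does not depend on $C_0$. Only boundedly many such exponents occur below, and we take $C_0$ larger than all of them. So $b(r)$ is small whenever $r$ is small, and $b(r)\ge r^2/2$ for every small integer $r\ge R$, where $R=\lceil\log^8n\rceil$.

Apply Theorem \ref{tt_thm} with radius $R$ to the automorphism group of $D$, acting on the underlying graph. The orbits of $H$ have small size. Let $\bar D$ be the quotient digraph, whose vertices are the $H$-orbits and whose arcs join distinct orbits joined by an arc of $D$. Along an arc of $\bar D$, every vertex of the first orbit has an outneighbor in the second. Following such arcs around a cycle of $\bar D$ produces a cycle of $D$ which is at least as long. So it suffices to find a long cycle in $\bar D$.

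Let $\Lambda$ be the nilpotent subgroup provided by Theorem \ref{tt_thm}. It acts on $\bar D$ with at most $k$ orbits and with stabilizers of order at most $k$. Thus $|\Lambda|\le kn$, and $n/|\Lambda|$ is small. Fix a vertex $o$ of $\bar D$, and let $S$ be the set of $g\in\Lambda$ such that $\bar D$ has a walk of length at most $2k$ from $o$ to $go$.

A \DEF{word} is a finite sequence of elements of $S$; inverses are not allowed. If a word has $j$ letters and product $g$, then concatenating translates of these walks gives a walk of length at most $2kj$ from $xo$ to $xgo$, for any $x\in\Lambda$. On the other hand, we write $|g|$ for the length of $g$ with respect to $S\cup S^{-1}$, both in $\Lambda$ and in its quotients. Let $b_\Lambda(r)$ be the number of $g\in\Lambda$ with $|g|\le r$.

The proof consists of six claims.

\claim1 The set $S$ generates $\Lambda$, and $|g|\le2\dist(o,go)+2$ for every $g\in\Lambda$. Moreover, $b_\Lambda(r)\le k\,b(2kr)$ and $b(r)\le\nu_0\,b_\Lambda(2r+1)$ for all $r$, where $\nu_0$ is small.

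\smallskip

The digraph of $\Lambda$-orbits on $\bar D$ is strongly connected and has at most $k$ vertices. So for every vertex $v$ of $\bar D$ there are $g_v,g'_v\in\Lambda$ and walks of length less than $k$ from $g'_vo$ to $v$ and from $v$ to $g_vo$. If $uv$ is an arc, then both $(g'_u)^{-1}g_u$ and $(g'_u)^{-1}g_v$ lie in $S$, so $|g_u^{-1}g_v|\le2$. Also $g^{-1}g_v\in S$ when $v=go$. This proves the first sentence.

The bound on $b_\Lambda(r)$ holds because $\dist(o,go)\le2k|g|$ and stabilizers have order at most $k$. Finally, a vertex $v$ within distance $r$ of $o$ is within distance $k$ of $g_vo$, and $|g_v|\le2r+1$. Since $b(k)$ and the $H$-orbits are small, this gives the bound on $b(r)$.

\bigskip

In particular $|S|$ is small, and $b_\Lambda(r)$ is small for small $r$.

Let $\Lambda=\Lambda_1\ge\Lambda_2\ge\cdots$ be the lower central series. The factor $\Lambda_j/\Lambda_{j+1}$ is generated by the left-normed commutators $[s_1,\dots,s_j]$ of elements of $S$. Adding these commutators one at a time and omitting redundant ones, we refine the series below $\Lambda_2$ to a chain of normal subgroups
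\[
 \Lambda_2=N_0>N_1>\dots>N_q=1 .
\]
Here $N_{i-1}/N_i$ is a central cyclic subgroup of $\Lambda/N_i$ of order $m_i\ge2$, generated by a commutator $z_i$ with $|z_i|\le4^k$. Note that $q\le\log|\Lambda|$.

\claim2 For each $i$ there are words $u_i,v_i$ with a small number of letters such that $v_i=z_iu_i$ in $\Lambda$. If $y$ is a small positive integer, then $\prod_i\min\{m_i,y\}$ is small.

\smallskip

Apply Lemma \ref{coupling_lem} to the Cayley digraph with arcs $(x,xs)$ for $s\in S\setminus\{1\}$. Its arcs form at most $|S|$ orbits under $\Lambda$. For some small $T$, the distributions $P^T(1,\cdot)$ and $P^T(z_i,\cdot)$ are at distance less than $1$. A common point of their supports gives $u_i$ and $v_i$.

For the second statement, the products $z_1^{a_1}\cdots z_q^{a_q}$ with $0\le a_i<\min\{m_i,y\}$ are distinct, and they all have length at most $4^kqy$.

\bigskip

Let $A=\Lambda/N_0$. We write this group additively and regard the elements of $S$ as elements of $A$.

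\claim3 There are $d\le5$, a lattice $\cL\subset\RR^d$, a homomorphism $\psi:A\to\RR^d/\cL$, and representatives $\phi(s)\in\RR^d$ of the points $\psi(s)$ $(s\in S)$ with the following properties.
\begin{enumerate}[label={\rm (\roman*)}]
\item We have $|\phi(s)|\le R$ for all $s\in S$, and there are $g_1,\dots,g_d\in S$ such that $\phi(g_1),\dots,\phi(g_d)$ is the standard basis.
\item There is a small integer $\sigma$ such that $|x|\le\sigma$ for every $x\in A$ for which $\psi(x)$ is within distance $1$ of $0$.
\end{enumerate}

\smallskip

Choose a maximal sequence $g_1,\dots,g_d$ in $S$ which satisfies no nontrivial relation $\sum c_ig_i=0$ in $A$ with all $|c_i|\le R$. If $d\ge6$, then $(R+1)^6\le b_\Lambda(6R)\le k(12kR)^5$, which is false for large $n$. So $d\le5$.

By maximality, each $s\in S$ satisfies a relation $n_ss=\sum_ia_{si}g_i$ with $1\le n_s\le R$ and $|a_{si}|\le R$. For $s=g_i$ we take the relation $s=g_i$. Put $\phi(s)=(a_{s1},\dots,a_{sd})/n_s$, and extend $\phi$ linearly to $\ZZ^S$. Let $\pi:\ZZ^S\to A$ be the natural surjection and put $\cL=\phi(\ker\pi)$. This is a finitely generated subgroup of $\mathbb Q^d$ containing $|A|\ZZ^d$, so it is a lattice. The map $\phi$ induces $\psi$, and (i) is clear.

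If $\psi(x)$ is within distance $1$ of $0$, then $x=\pi(c)$ for some $c\in\ZZ^S$ with $|\phi(c)|\le1$. The chosen relations lie in the kernels of both $\pi$ and $\phi$. So we may use them to arrange that $0\le c_s<n_s$ for all $s\notin\{g_1,\dots,g_d\}$. Since $|\phi(c)|\le1$, the remaining coefficients then have absolute value at most $1+|S|R^2$. This proves (ii).

\bigskip

Let $\lambda_1\le\dots\le\lambda_d$ be the lengths in a reduced basis of $\cL$. By (3)(ii), a subset of the torus $\RR^d/\cL$ of diameter at most $1$ has a small preimage in $A$. Subdividing a fundamental parallelepiped into such subsets, we see that
\begin{equation}
\label{eq:volume}
 |A|\Big/\prod_{i=1}^d\max\{1,\lambda_i\}\quad\text{is small.}
\end{equation}
The next claim is where we use the lower bound on the growth.

\claim4 We have $d\ge2$, and $\lambda_{d-1}$ exceeds any prescribed small quantity.

\smallskip

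Suppose instead that $d\le1$ or that $\lambda_{d-1}$ is small. A ball of radius $y\ge1$ in the torus is covered by $O(y\prod_{i<d}\max\{1,\lambda_i\})$ sets of diameter at most $1$. So there is a small integer $\nu_1$ such that, for all $y\ge1$, at most $\nu_1y$ elements of $A$ have length at most $y$.

Put $y=2\nu_1$ and let $s,s'\in S$. The $(y+1)^2$ sums $is+js'$ with $0\le i,j\le y$ have length at most $2y$, so two of them coincide. Thus $es=e's'$ in $A$ for some integers $e,e'$ of absolute value at most $y$, not both zero.

The commutator $[s_1,\dots,s_j]$ induces a multilinear map $A^j\to\Lambda_j/\Lambda_{j+1}$, which vanishes when its first two arguments are equal. Applying the relation above to $s_1$ and $s_2$, we see that this commutator has order at most $y$ modulo $\Lambda_{j+1}$. Hence $m_i\le y$ for all $i$, and $|N_0|$ is small by (2).

It now follows from (1) that $b(r)\le\nu_2r$ for all $r\ge1$, where $\nu_2$ is small. Taking a small integer $r>\max\{R,2\nu_2\}$ contradicts $b(r)\ge r^2/2$. This proves claim (4).

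\bigskip

We now fix the parameters of the ring. Extend $\phi$ additively to words, and put
\[
 \omega=u_1u_2\cdots u_q\prod_{s\in S}s^\sigma,\qquad \ell_0=\lceil|\phi(\omega)|\rceil+1 .
\]
A \DEF{segment of level $i$} is a word $y_1y_2\cdots y_qy$, where $y_j\in\{u_j,v_j\}$ for $j\le i$, where $y_j=u_j$ for $j>i$, and where $y$ is any word with at most $2\sigma|S|+50\ell_0$ letters. Let $\ell$ be the largest number of letters in a segment of any level, and set
\begin{gather*}
 \rho=8k\ell+2,\qquad \rho'=\rho R+2,\qquad W=\lceil C_1\rho'\rceil,\\
 \Phi=b_\Lambda(W\ell+\rho),\qquad J=20\Phi\lceil\log n\rceil .
\end{gather*}
All these quantities are small.

Given segments $\beta_t$ $(t\in\ZZ)$, define their \DEF{partial products} $x_t\in\Lambda$ by $x_0=1$ and $x_{t+1}=x_t\beta_t$. A \DEF{tour of level $i$ and period $L$} is a sequence of segments of level $i$ with $\beta_{t+L}=\beta_t$, such that $x_L\in N_i$ and
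\begin{equation}
\label{eq:tour}
 |x_s^{-1}x_t|\le\rho\ \text{ in }\Lambda/N_i\quad\Longrightarrow\quad|t-s|_L\le W .
\end{equation}

\claim5 There is a tour of level $0$ and period $L\ge2J^2$ such that $|A|/L$ is small.

\smallskip

By (4) we may assume that $\lambda_{d-1}\ge4C_1\rho'^4\ell_0J^2$. Apply Lemma \ref{lattice_lem} with $\rho'$ in place of $\rho$ to obtain $X$ and $\xi$. Put $L=\lfloor X/\ell_0\rfloor$. Then $L\ge2J^2$, and $|A|/L$ is small by \eqref{eq:volume}.

The vector $\xi/L$ lies in $[\ell_0,8\ell_0]^d$, so $\zeta=\xi/L-\phi(\omega)$ lies in $[1,9\ell_0]^d$. For $0\le t<L$ let
\[
 \beta_t=\omega\,g_1^{c_1}\cdots g_d^{c_d},\qquad\text{where } c_j=\lfloor(t+1)\zeta_j\rfloor-\lfloor t\zeta_j\rfloor .
\]
Then $\phi(\beta_0\cdots\beta_{t-1})$ is within $1$ of $t\xi/L$ for $0\le t\le L$. In particular $\psi(x_L)$ is within $1$ of $0$. By (3)(ii), we have $x_L=\sum_sa_ss$ in $A$ with all $|a_s|\le\sigma$. In the last segment $\beta_{L-1}$, replace each factor $s^\sigma$ of $\omega$ by $s^{\sigma-a_s}$. Now $x_L=0$ in $A$, and $x_0,\dots,x_{L-1}$ are unchanged. Extend the sequence periodically. As $\xi\in\cL$, the point $\psi(x_t)$ is within $1$ of $t\xi/L$ in the torus for every $t\in\ZZ$.

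Suppose that $|x_t-x_s|\le\rho$ in $A$. We may assume that $|t-s|\le L/2$. Then $(t-s)\xi/L$ is within $\rho R+2=\rho'$ of $\cL$. By Lemma \ref{lattice_lem}(ii), we have $|t-s|\le C_1\rho'L/X\le W$. This proves \eqref{eq:tour}.

\claim6 Let $1\le i\le q$. If there is a tour of level $i-1$ and period $L\ge2J^2$, then there is a tour of level $i$ and period $ML$ for some integer $M\ge m_i/\min\{m_i,J^2\}$.

\smallskip

We work in $\Lambda/N_i$ and write $z=z_i$ and $m=m_i$, so that $z$ is central of order $m$. Let $F$ be the set of integers $E$ with $|z^E|\le W\ell+\rho$. It is a union of at most $\Phi$ residue classes modulo $m$.

If $m<J^2$, put $M=1$. Otherwise put $Y=m/J$, so that $J\le Y\le n$. We then choose a prime $M\in(Y,2Y]$ such that
\begin{equation}
\label{eq:prime}
 \Bigl|\frac cM-\frac Em\Bigr|\ge\frac1m\qquad\text{for all $E\in F$ and all integers $c$ not divisible by $M$.}
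\end{equation}
To see that this is possible, note that the fractions $c/M$ in question are reduced, so any two of them differ by at least $1/(4Y^2)$. Each residue class in $F$ therefore excludes at most $8Y^2/m+1\le9Y/J$ primes. In total at most $0.45\,Y/\log n$ primes are excluded. By the prime number theorem, $(Y,2Y]$ contains at least $Y/(2\log n)$ primes.

Let $y_t$ be the partial products of the given tour, and write $y_L=z^a$. Choose an integer $h$ with $0\le hm/M-a<2m/M$, taking $h$ not divisible by $M$ if $M>1$. This is possible since two consecutive integers qualify. Put
\[
 \theta=(hm/M-a)/L .
\]
Since $2m/M\le2J^2\le L$, we have $0\le\theta\le1$. Replace $u_i$ by $v_i$ in the segment $\beta_t$ precisely when $\lfloor\theta(t+1)\rfloor>\lfloor\theta t\rfloor$. As $\theta ML=hm-aM$ is an integer, the new sequence has period $ML$. Each replacement multiplies the value of a segment by the central element $z$, so the new partial products are
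\[
 x_t=y_tz^{\lfloor\theta t\rfloor}.
\]
In particular $x_{ML}=z^{aM+\theta ML}=z^{hm}=1$.

Suppose that $|x_s^{-1}x_t|\le\rho$. The same inequality holds in $\Lambda/N_{i-1}$, where the old and new partial products agree. So $t=s'+jL$ for some integers $j$ and $s'$ with $|s'-s|\le W$. If $M=1$ this proves \eqref{eq:tour}, so assume that $M$ is prime. We have $x_t=x_{s'}z^E$, where
\[
 E=ja+\lfloor\theta t\rfloor-\lfloor\theta s'\rfloor .
\]
Since $\theta t-\theta s'=j(hm/M-a)$, we have $|E-jhm/M|<1$. Also
\[
 |z^E|\le|x_{s'}^{-1}x_s|+|x_s^{-1}x_t|\le W\ell+\rho,
\]
so $E\in F$. By \eqref{eq:prime}, $M$ divides $jh$, and hence it divides $j$. Thus $|t-s|_{ML}\le W$, and claim (6) follows.

\bigskip

Claims (5) and (6) give a tour of level $q$. Let $L$ be its period. Since $|\Lambda|=|A|\prod_im_i$ and $\prod_i\min\{m_i,J^2\}$ is small by (2), the ratio $|\Lambda|/L$ is small. So $n/L$ is small, and in particular $L>4W$.

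The segment $\beta_t$ gives a walk $W_t$ in $\bar D$ from $x_to$ to $x_{t+1}o$ of length at most $2k\ell$. As $x_L=1$, we may index these walks by $\ZZ_L$. If $W_s$ meets $W_t$, then $\dist(x_so,x_to)\le4k\ell$, so $|x_s^{-1}x_t|\le\rho$ by (1), and $|t-s|_L\le W$ by \eqref{eq:tour}. The walks therefore form an $(L,W)$-ring. By Lemma \ref{ring_lem}, $\bar D$ has a cycle of length at least $L/(2W)$, and this is at least $n/\log^{C_0}n$.
\end{proof}

\section{Main Theorem}

It remains to combine the two growth lemmas with Theorem \ref{dm_thm}.

\begin{proof}[Proof of Theorem \ref{main_thm}]
By decreasing $c$, we may assume that $n$ is sufficiently large.

We first reduce the number of arc orbits. Start with no arcs, and repeatedly add an orbit of arcs under the automorphism group which joins two different components. At each stage the components all have the same size, so their number is at least halved. After at most $\log n$ steps we have a connected vertex transitive spanning subdigraph. Let $D$ be this subdigraph, and let $b$ be its growth function. Put $r_0=\log^8n$ and $r_1=\log^{C_0}n$.

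If $b(r)\ge r^5$ for some integer $r$ with $r_0\le r\le31r_1^2$, then Lemma \ref{fast_lem} gives the required cycle. So we may assume that $b(r)<r^5$ throughout this range. In particular a ball of radius $\lfloor31r_1^2\rfloor$ has fewer than $n$ vertices, so the diameter of $D$ exceeds $31r_1^2$.

Suppose next that $b(r)<r^2/2$ for some integer $r$ with $r_0\le r\le r_1$. Then there is an integer $j$ with $0\le j<r$ and $b(j+1)-b(j)\le j$, since otherwise $b(r)\ge1+r(r+1)/2$. Let $A$ be a ball of radius $j$, and put $k=|\partial A|$. Then $k\le j$, the depth of $A$ is at least $j+1$, and $|A|\le n/2$. Moreover $A\cup\partial A$ induces a connected subgraph, and the diameter is at least $31(k+1)^2$. By Theorem \ref{dm_thm}, the underlying graph is $(s,t)$-ring-like with $st\le r_1/2$. Lemma \ref{ringlike_lem} now gives a cycle of length at least $2n/r_1$.

In the remaining case, $r^2/2\le b(r)\le r^5$ for all integers $r$ with $r_0\le r\le r_1$, and Lemma \ref{slow_lem} applies.
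\end{proof}

\end{document}
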